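\documentclass[english]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\theoremstyle{plain}
\newtheorem*{bigtheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{hypo}[theo]{Hypothesis}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exa}[theo]{Example}
\newcommand{\g}{\mathfrak g}\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}\newcommand{\fu}{\mathfrak u}
\newcommand{\X}{\mathfrak X}\newcommand{\Fl}{\mathcal F}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\K}{\mathcal K}\newcommand{\D}{\mathcal D}
\newcommand{\Sp}{\mathbb S}\newcommand{\T}{\mathsf T}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\Af}{\mathbb A_f}

\title{Classical forms of singular weight and a Dirac operator on completed cohomology}
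\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We recover the coherent cohomology of a Shimura variety, in every weight, from the locally analytic vectors of its completed cohomology. It is computed by Kostant's cubic Dirac operator, corrected by operators which include the Sen operator. No assumption is made on the type of the variety, the prime $p$, the slope, or the regularity of the weight. On the part of the cohomology which is concentrated in the middle degree, we deduce an exact count of the classical forms of small slope, and a Hodge--Tate criterion for classicality which is valid on any number of walls.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A classicality theorem locates the classical automorphic forms inside a larger $p$-adic space. For overconvergent modular forms the first one is due to Coleman (\cite{Co}). The method of analytic continuation (\cite{Bu}, \cite{Ka}) was extended by Bijakowski (\cite{Bi}) to unitary Shimura varieties whose ordinary locus may be empty, and Boxer and Pilloni (\cite{BP}) treated all degrees of coherent cohomology. These results rest on an inequality between the slope and the weight. They do not reach infinite slope, nor the modular forms of weight one, nor the Siegel forms of weight two which correspond to abelian surfaces.

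Completed cohomology has the advantage of seeing all slopes. In regular weight, Emerton (\cite{Em1}) recovers the classical cohomology from it by taking locally algebraic vectors. In singular weight there is no algebraic representation to use, and the forms only occur in coherent cohomology. Our purpose is to find what replaces the locally algebraic vectors.

Consider first the modular curve. Let $\Pi$ be the space of locally analytic vectors in the completed $H^1$ with coefficients in $\mathbb C_p$, on which the centre of $\mathfrak{gl}_2$ acts as it does in weight one. Besides the usual operators $e,f,h$, it carries the Sen operator. A suitable affine function $\theta$ of the latter satisfies $\theta^2=(h+1)^2+4fe$. The right-hand side has a second square root, which acts on $\Pi^2$:
$$\Delta=\begin{pmatrix}1+h&2f\\2e&1-h\end{pmatrix}.$$
We thus get a periodic complex
\begin{equation}\label{curve}
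\cdots\longrightarrow\Pi^2\xrightarrow{\Delta-\theta}\Pi^2\xrightarrow{\Delta+\theta}\Pi^2\xrightarrow{\Delta-\theta}\cdots
\end{equation}
We will see that its two cohomology groups are exactly $H^0(\omega)$, the space of classical forms of weight one of all levels at $p$, and $H^1(\omega)$.

Now let $(G,X)$ be a Shimura datum of dimension $d$, with the usual convention on the centre (section \ref{notations}), and let $\Pi^j$ be the locally analytic completed cohomology in degree $j$. It has an action of $\g=\operatorname{Lie}G$, and a commuting action of the centre $Z(\m)$ of the enveloping algebra of the Levi subalgebra. The Sen operator belongs to $Z(\m)$. For each weight $\kappa$, these two actions give an explicit odd operator $\D$ of square zero, which generalizes (\ref{curve}). We write $H_\D(\Pi^j,\kappa)$ for its cohomology, which is graded by $\Z/2$. Let $H^i(\kappa)$ be the coherent cohomology of weight $\kappa$ of the toroidal compactifications, in the limit over all levels.

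\begin{bigtheo}[Theorem \ref{main}]
For every weight $\kappa$, regular or not, there is a $G(\Af)$-equivariant spectral sequence
$$E_2^{a,j}=H^a_\D(\Pi^j,\kappa)\Longrightarrow\mathbf H^{a+j},\qquad a\in\Z/2,\quad 0\le j\le d,$$
where $\mathbf H^a$ has a finite filtration whose graded pieces are the $H^i(\kappa)$ with $i\equiv a \bmod 2$, each occurring once.
\end{bigtheo}

This is a $p$-adic counterpart of the description of coherent cohomology by automorphic forms (\cite{Ha}, \cite{Su}), which is itself closely related to Dirac cohomology (\cite{HP}). At a system of Hecke eigenvalues which only occurs in the middle degree, the spectral sequence becomes an isomorphism (Corollary \ref{middle}).

The idea of the proof is visible on (\ref{curve}). A locally analytic function on the modular curve of infinite level is locally a power series in two Hodge--Tate periods $x,y$, whose coefficients are functions of finite level. One has $\theta=1+x\partial_x+y\partial_y$, and
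$$\Delta+\theta=2\begin{pmatrix}\partial_x\\\partial_y\end{pmatrix}\begin{pmatrix}x&y\end{pmatrix},\qquad
\Delta-\theta=2\begin{pmatrix}y\\-x\end{pmatrix}\begin{pmatrix}-\partial_y&\partial_x\end{pmatrix}.$$
By the Poincar\'e lemma, the only cohomology is given by the pairs $(u,v)$ such that $xu+yv$ has finite level. In general, we show that the Dirac complex of sheaves is unchanged by a twist which makes the weight regular, and in regular weight we compare it with Lie algebra cohomology.

We then return to finite slope. Suppose that $G$ is quasi-split at $p$, and localize at a maximal ideal of the Hecke algebra which only occurs in degree $d$. Let $H$ be a generalized eigenspace of overconvergent classes, in the sense of Emerton's Jacquet module. It is a Galois representation of finite dimension, with scalars extended to $\mathbb C_p$. The action of $Z(\m)$ cuts out in it a direct summand $H_\nu$ attached to $\kappa$.

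\begin{bigtheo}[Theorem \ref{classical}]
Suppose that the eigenvalues have small slope, for example that they are ordinary. Let $c$ be the dimension of the corresponding generalized eigenspace in $\bigoplus_iH^i(\kappa)$. Then $c$ is given by an explicit formula in terms of $H_\nu$. One has $c\le\dim H_\nu$, with equality if and only if the Sen operator is semisimple on $H_\nu$. If the weight lies on exactly one wall, then
$$c=\dim H_\nu-2\operatorname{rank}(\text{nilpotent part of the Sen operator on }H_\nu).$$
\end{bigtheo}

The relation between the Sen operator and classicality in singular weight was discovered by Pan (\cite{Pa}), who computed the highest weight vectors of $\Pi$ for the modular curve. Boxer, Calegari, Gee and Pilloni (\cite{BCGP}) extended it to ordinary Siegel forms of genus two, by identifying the Sen operator with a Cousin map. The last formula above is a numerical form of that identity, for a general Shimura variety. For classicality in regular weight and infinite slope, see the work of Jiang (\cite{Ji}) on Hilbert varieties. As far as we know, the first theorem is new even for the modular curve. Note that the criterion in the second theorem bears on the whole generalized eigenspace, and not on one irreducible constituent of it.

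Our geometric input is the work of Rodr\'iguez Camargo (\cite{RC}). The algebraic tools are due to Kostant (\cite{Ko1}, \cite{Ko2}), and the filtration in Lemma \ref{twist} is the one used by Beilinson and Bernstein (\cite{BB}). Translation to a singular character was applied to locally analytic representations by Ding (\cite{Di}), and to the locally analytic sheaf of a Shimura curve by Qiu and Su (\cite{QS}).

Section 1 contains the geometric facts that we need. Section 2 is purely algebraic and introduces the Dirac complex. The two theorems are proved in sections 3 and 4.

\section{Shimura varieties of infinite level}

\subsection{Notations}\label{notations}

Let $(G,X)$ be a Shimura datum and $d=\dim X$. We suppose that the centre of $G$ has the same split rank over $\Q$ and over $\mathbb R$. This can be arranged by dividing $G$ by a central torus. We fix an isomorphism between $\mathbb C$ and $C=\mathbb C_p$. Lie algebras and algebraic representations are taken over $C$.

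Let $T\subset B\subset G_C$ be a maximal torus and a Borel subgroup, and $U$ the unipotent radical of $B$. Let $l=\dim T$, let $W$ be the Weyl group, and $\rho$ the half sum of the positive roots. The target of the Hodge--Tate period map is a flag variety $\Fl=G_C/P$. We choose $P$ so that it contains the Borel subgroup \emph{opposite} to $B$, and write $P=MN$ with $T\subset M$. Gothic letters denote the Lie algebras. Let $\mu\in\ft$ be the derivative of the Hodge cocharacter, with the sign for which it acts on $\n$ by $-1$. Its centralizer is $\m$.

Let $S=\operatorname{Sym}\ft$, and let $\theta\in\ft^\vee\otimes S$ be the tautological point of $\operatorname{Spec}S=\ft^\vee$. We identify $Z(\g)$ with $S^W$ and $Z(\m)$ with $S^{W_M}$. In both cases the normalization is that a highest weight vector of weight $\eta$ has character $\eta+\rho$. With our choice of $P$, the inclusion $S^W\subset S^{W_M}$ sends $z\in Z(\g)$ to the element of $Z(\m)$ congruent to it modulo $\n U(\g)$.

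A representation $E$ of $P$ defines an equivariant vector bundle $\cE$ on $\Fl$. Those defined by $\g,\mathfrak p,\n,\m$ are denoted by $\g^0,\mathfrak p^0,\n^0,\m^0$. A representation $E$ of $M$ also defines an automorphic vector bundle, and we write $\omega^E$ for its canonical extension to a toroidal compactification $X_K^{tor}$. A weight is an $M$-dominant element $\kappa\in X^*(T)$. We write $E_\kappa$ for the representation of highest weight $\kappa$, and
$$\omega^\kappa=\omega^{E_\kappa},\qquad H^i(\kappa)=\varinjlim_K H^i(X^{tor}_K,\omega^\kappa).$$
This is an admissible representation of $G(\Af)$, independent of the cone decompositions (\cite{Ha}).

\subsection{The locally analytic sheaf}

Fix a neat tame level $K^p$ and a cone decomposition. Let $\X$ be the inverse limit over $K_p$ of the topological spaces of the adic spaces $X^{tor}_{K^pK_p}$. It is spectral, of cohomological dimension at most $d$. Let $\cO$ be the sheaf of locally analytic vectors in the completed structure sheaf. The subsheaf $\cO^{sm}$ killed by $\g$ consists of the functions which are locally of finite level. We view $\omega^E$ as an $\cO^{sm}$-module, so that $H^i(\X,\omega^\kappa)=H^i(\kappa)^{K^p}$. Put
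$$\Pi^j(K^p)=(\widetilde H^j(K^p,\Z_p)\widehat\otimes C)^{la},\qquad \Pi^j=\varinjlim_{K^p}\Pi^j(K^p).$$

\begin{theo}[\cite{RC}, section 4 and Theorems 1.1.8--1.1.10]\label{input}\
\begin{enumerate}
\item There are natural isomorphisms $H^j(\X,\cO)\simeq\Pi^j(K^p)$ of solid $C$-vector spaces.
\item The Hodge--Tate period map makes $\cO$ an $\cO_\Fl$-algebra, compatibly with $\g$. For representations $E$ of $M$ there are $\g$-equivariant isomorphisms $\cO\otimes_{\cO_\Fl}\cE\simeq\cO\otimes_{\cO^{sm}}\omega^E$, compatible with tensor products.
\item The subbundle $\n^0$ of $\g^0=\cO_\Fl\otimes\g$ acts by zero on $\cO$.
\item The arithmetic Sen operator of $\Pi^j(K^p)$ is, up to sign, the action of the section $\mu$ of $\m^0$.
\end{enumerate}
\end{theo}

We have trivialized the Tate twists, and (2) fixes our labelling of the automorphic bundles. These constructions are functorial for the action of $G(\Af)$, and for the refinement of the level and of the cone decomposition. Thus $G(\Af)$ acts on cohomology after passing to the direct limit over these two data.

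Consider an $\cO_\Fl$-module with a compatible action of $\g$ and killed by $\n^0$, such as $\cO\otimes\cE$ for a representation $E$ of $M$. An element of $Z(\m)$ gives a $G$-invariant section of $U(\m^0)$. Hence $Z(\m)$ acts on this module, and commutes with $\g$ and $\cO_\Fl$. The algebra $Z(\g)$ acts through $Z(\g)\subset Z(\m)$. Indeed, $z\in Z(\g)$ and its image are invariant sections of the quotient of $\cO_\Fl\otimes U(\g)$ by the ideal generated by $\n^0$, and they agree in the fibre $U(\g)/\n U(\g)$.

In particular $\Pi^j$ is a module over $U(\g)\otimes_{Z(\g)}Z(\m)$. The action of $Z(\m)$ is continuous and commutes with $G(\Af)$.

\subsection{Lie algebra cohomology}

The next proposition is a form of geometric Sen theory. We include a proof, which uses the power series method of \cite{BC} and \cite{Pa}.

\begin{prop}\label{poincare}
Let $E$ be a representation of $P$. The cohomology sheaves of the Chevalley--Eilenberg complex $C^\bullet(\g,\cO\otimes\cE)$ are
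$$\mathcal H^j(\g,\cO\otimes\cE)\simeq\omega^{H^j(\n,E)}.$$
If $E'$ is an irreducible summand of $H^j(\n,E)$, then the action of $Z(\m)$ on the factor $\cO$ induces on $\omega^{E'}$ the character of the dual of $E'$.
\end{prop}

\begin{proof}
Let $\mathfrak a=\g^0/\n^0$. We first show that the de Rham complex $\cO\otimes\Lambda^\bullet\mathfrak a^\vee$ is a resolution of $\cO^{sm}$. We work near a point $x\in\X$. The local ring $\cO_x^{sm}$ is henselian, and its residue field $k$ is a henselian valued field. By the Ax--Sen--Tate theorem, the values at $x$ of the sections of $\cO$ lie in the completion $\widehat k$.

The $M$-torsor $G/N\to\Fl$ is Zariski locally trivial. By Theorem \ref{input}(2), the automorphic $M$-torsor therefore has a point over $\widehat k$. Being smooth, it has a point over $k$, and then over $\cO^{sm}_x$. Such a point lifts the period map near $x$ to a $\g$-equivariant map to $G/N$. The pullback of $\mathfrak a$ to $G/N$ is the tangent bundle. Choose \'etale coordinates $y_i$ on $G/N$, and lift the dual vector fields to sections $\partial_i$ of $\cO_{G/N}\otimes\g$. They act on $\cO$ by commuting derivations, with $\partial_iy_j=\delta_{ij}$. Our complex is their Koszul complex, and their common kernel is $\cO^{sm}$.

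Let $f$ be a section of $\cO$ on a quasi-compact neighbourhood of $x$. For a small subgroup $K_p$, the functions $f$, $y_j$ and the coefficients of the $\partial_j$ lie in the Banach algebra of $K_p$-analytic vectors. The $\partial_j$ are bounded on it, say by $b$. Fix $i$, and $\epsilon>0$ with $\epsilon b<p^{-1/(p-1)}$. After shrinking the neighbourhood, there is a section $y'$ of $\cO^{sm}$ with $|y_i-y'|\le\epsilon$. After shrinking $K_p$, the analytic norm of $y_i-y'$ is at most $\epsilon$ as well. These operations do not increase the norms of the $\partial_i^nf$. Hence
$$I(f)=\sum_{n\ge0}\frac{(-1)^n(y_i-y')^{n+1}}{(n+1)!}\,\partial_i^nf$$
converges in $\cO$. We have $\partial_iI(f)=f$, and $\partial_jI(f)=0$ if $j\ne i$ and $\partial_jf=0$. So $\partial_i$ is surjective on the common kernel of $\partial_1,\dots,\partial_{i-1}$, which proves the claim.

By Theorem \ref{input}(2), the complex $\cO\otimes\cE'\otimes\Lambda^\bullet\mathfrak a^\vee$ is then a resolution of $\omega^{E'}$, for every representation $E'$ of $M$. The Hochschild--Serre spectral sequence of the ideal $\n^0\subset\g^0$ gives the formula. Finally, $\omega^{E'}\subset\cO\otimes\cE'$ is killed by the diagonal action of $\m^0$. Its sections are thus $\m^0$-linear maps $\cE'^\vee\to\cO$, and this gives the action of $Z(\m)$.
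\end{proof}

\section{The Dirac complex}

We fix a non-degenerate invariant symmetric form on $\g$, rational and positive definite on $X_*(T)$. We use it to identify $\ft$ and $\ft^\vee$, and write $|\sigma|^2=(\sigma,\sigma)$. Let $\Omega\in Z(\g)$ be the element corresponding to $|\theta|^2$.

For $\nu\in\rho+X^*(T)$, let $R_\nu$ be the local ring of $S$ at $\nu$, and put
$$A_\nu=U(\g)\otimes_{Z(\g)}R_\nu.$$
Let $V_\nu$ be the irreducible finite-dimensional $\g$-module with extremal weight $-\nu$.

\subsection{Translation}

On a tensor product $Y\otimes V$, we always let $\Omega$ act diagonally, and $\theta$ act through $Y$.

\begin{lemm}[\cite{Ko1}]\label{kostant}
Let $\mathfrak l$ be $\g$ or $\m$. Let $Y$ be a module over $U(\mathfrak l)\otimes_{Z(\mathfrak l)}S$, and $V$ an irreducible finite-dimensional $\mathfrak l$-module. Then $\prod_\eta(\Omega-|\theta+\eta|^2)$ vanishes on $Y\otimes V$, where $\eta$ runs over the distinct weights of $V$.
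\end{lemm}

\begin{proof}
The product is invariant in $\theta$ under the Weyl group of $\mathfrak l$, so it is an element of $U(\mathfrak l)\otimes\operatorname{End}V$. The annihilators of the Verma modules have zero intersection, so we may suppose that $Y$ is the Verma module of highest weight $\sigma-\rho$. Then $Y\otimes V$ has a filtration indexed by the weights $\eta$. Its graded pieces are sums of Verma modules of highest weight $\sigma+\eta-\rho$, on which $\Omega=|\sigma+\eta|^2$.
\end{proof}

For $\eta\ne-\nu$, both $|\theta+\eta|^2$ and $|\theta+\eta|^2-|\theta-\nu|^2$ are units of $R_\nu$, by positivity. So for an $A_\nu$-module $Y$, the submodule
$$\T Y=\ker(\Omega-|\theta-\nu|^2)\subset Y\otimes V_\nu$$
is the image of an idempotent, given by a fixed element of $R_\nu[\Omega]$. The functor $\T$ is exact, and $\Omega$ is invertible on the complement of $\T Y$.

\subsection{The operator}

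Consider the Clifford algebra with odd generators $\gamma(x)$ for $x\in\g$, and $\xi(h)$ for $h\in\ft$, whose anticommutators are
$$\{\gamma(x),\gamma(x')\}=2(x,x'),\qquad\{\xi(h),\xi(h')\}=-2(h,h'),\qquad\{\gamma(x),\xi(h)\}=0.$$
Since $\dim\g+l$ is even, it is the endomorphism algebra of a $\Z/2$-graded space $\Sp$. The vectors killed by $\gamma(\fu)$ and by all the $\gamma(h)+\xi(h)$ form a line. We choose the grading so that this line has the parity of $\dim\g$.

Let $(x_a)$ be an orthonormal basis of $\g$. The Lie algebra $\g$ acts on $\Sp$ by $\alpha(x)=\frac14\sum_a\gamma([x,x_a])\gamma(x_a)$. The weights are $\rho$ minus sums of positive roots. The weight space $\Sp_\rho$ has dimension $2^l$, and is the simple module for the algebra generated by $\gamma(\ft)$ and $\xi(\ft)$. Kostant's cubic Dirac operator is
$$D=\sum_a x_a\otimes\gamma(x_a)+\frac13\sum_a1\otimes\gamma(x_a)\alpha(x_a).$$
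It is $G$-invariant, and by \cite{Ko2} (see also \cite{Me}, chapter 7) it satisfies
\begin{equation}\label{square}
D^2=\Omega\otimes1,\qquad\{D,\gamma(x)\}=2L_x,\quad\text{where }L_x=x\otimes1+1\otimes\alpha(x).
\end{equation}

\begin{defi}
The Dirac complex of an $A_\nu$-module $Y$ is
$$\K_\nu(Y)=\T Y\otimes\Sp,\qquad\D=D+\xi(\theta-\nu).$$
\end{defi}

We have $\D^2=\Omega-|\theta-\nu|^2=0$. We regard a $\Z/2$-graded complex as a periodic complex. Note that
\begin{equation}\label{homotopy}
\{\D,\gamma(x)\}=2L_x,\qquad\{\D,\xi(h)\}=-2(\theta-\nu)(h),
\end{equation}
so $L_x$ and $\theta-\nu$ act by zero on the cohomology. The weights of $V_\nu\otimes\Sp$ lie in $X^*(T)$, so this space is a representation of $G$. Thus a subgroup of $G(C)$ which acts compatibly on $Y$ also acts on $\K_\nu(Y)$.

\begin{lemm}\label{top}
Let $v\in\T Y$ be killed by $\fu$, and of weight $\sigma-\rho$ with $\sigma\in\ft^\vee\otimes R_\nu$. Then $D$ agrees with $\gamma(\sigma)$ on $v\otimes\Sp_\rho$.
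\end{lemm}

\begin{proof}
It suffices to treat the generator $v$ of the Verma module with coefficients in $R_\nu$. Then $D$ preserves the top weight space $R_\nu v\otimes\Sp_\rho$. On this space, the odd operator $D-\gamma(\sigma)$ anticommutes with $\gamma(\ft)$ and $\xi(\ft)$, by (\ref{square}). These generate $\operatorname{End}\Sp_\rho$, so the operator is zero.
\end{proof}

\subsection{The regular case}

If $\varphi\in\Lambda\g^\vee$ is odd and invariant, then $d+\varphi\wedge$ is a differential on any Chevalley--Eilenberg complex of $\g$, graded modulo $2$. We write it $d+\varphi$.

\begin{prop}\label{regular}
Suppose that $\nu$ is dominant and regular, and let $F$ be the representation of $G$ of highest weight $\nu-\rho$. There exist an invariant form $\varphi$, with components in odd degrees at least $3$, and a quasi-isomorphism
$$\big(C^\bullet(\g,F^\vee\otimes Y),d+\varphi\big)\longrightarrow\K_\nu(Y),$$
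functorial in the $A_\nu$-module $Y$ and compatible with the action of $G$.
\end{prop}

\begin{proof}
Write $A=A_\nu$, $R=R_\nu$, $Z=Z(\g)$ and $m=\dim\g$. Consider the complexes
$$\mathcal P=\K_\nu(A),\qquad\mathcal C=C^\bullet(\g,F^\vee\otimes A)$$
of finitely generated projective right $A$-modules. The group $G$ acts rationally on them, through the adjoint action on $A$. It suffices to construct $\varphi$, and an equivariant map $(\mathcal C,d+\varphi)\to\mathcal P$ which is a homotopy equivalence.

Since $\nu$ is regular, $R$ is a localization of an \'etale $Z$-algebra. So $R$ is a direct factor of $R\otimes_ZR$, and every $A$-module $Y$ is a direct summand of $A\otimes_{U(\g)}Y$. It follows that $A$ has global dimension at most $m$, on both sides. We also have $F^\vee\otimes_{U(\g)}A=F^\vee$, where $F^\vee$ is viewed as a right module. By Poincar\'e duality, $(\mathcal C,d)$ is therefore a free resolution of $F^\vee$, with an augmentation $\varepsilon:\mathcal C^m\to F^\vee$.

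\emph{First step: the cohomology of $\mathcal P$ is a sum of copies of $F^\vee$.} It is finitely generated over the noetherian ring $A$ and killed by $\theta-\nu$, so it is finitely generated over $U(\g)$. The derivative along $x$ of the action of $G$ on $\mathcal P$ is $L_x$ minus the right multiplication by $x$. By (\ref{homotopy}), the right action of $\g$ on $H(\mathcal P)$ thus comes from a rational representation of $G$. Hence $H(\mathcal P)$ has finite dimension. Since $Z$ acts on it through $\nu$, we get $H(\mathcal P)=F^\vee\otimes I$, for a $\Z/2$-graded vector space $I$.

\emph{Second step: $I$ is a line, of the parity of $m$.} Take $Y=U(\g)\otimes_{U(\fb)}R$, where $\fb$ acts on $R$ by $\theta-\rho$. As $A$ has finite global dimension, there is a convergent spectral sequence
$$\operatorname{Tor}^{U(\g)}_\bullet(F^\vee,Y)\otimes I=\operatorname{Tor}^A_\bullet(H(\mathcal P),Y)\Longrightarrow H(\K_\nu(Y)).$$
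By Kostant's theorem, the weights of $H^q(\fu,F)$ are the $w\nu-\rho$ with $w$ of length $q$. Only $w=1$ survives the localization at $\nu$. So $\operatorname{Tor}^{U(\g)}_\bullet(F^\vee,Y)=\operatorname{Tor}_\bullet^{U(\fb)}(F^\vee,R)$ is a line in degree $0$, and $I\simeq H(\K_\nu(Y))$.

The filtration used in Lemma \ref{kostant} shows that $\T Y$ is the Verma module over $R$ of highest weight $\theta-\nu-\rho$. Thus $\K_\nu(Y)$ is a direct sum of subcomplexes on which $\ft$ acts by $\theta-\nu-\beta$, where $\beta$ is a sum of positive roots. If $\beta\ne0$, some $L_h$ is both invertible and null-homotopic, and the subcomplex is acyclic. For $\beta=0$, Lemma \ref{top} gives the complex $R\otimes\Sp_\rho$ with differential $(\gamma+\xi)(\theta-\nu)$. The operators $(\gamma+\xi)(h)$ generate an exterior algebra, over which $\Sp_\rho$ is free of rank one. So this is the Koszul complex of the regular sequence $\theta-\nu$. Its cohomology is the line which we used to fix the grading of $\Sp$.

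\emph{Third step: construction of the map.} All maps will be $A$-linear and equivariant. Each $\mathcal C^j$ is the tensor product of $A$ with a finite-dimensional representation of $G$, so such maps from $\mathcal C^j$ can be lifted along surjections. We look for an even map $f=\sum f_k$, with $f_k:\mathcal C^{m-k}\to\mathcal P$, and for $\varphi=\sum\varphi_k$, such that $e=\D f-f(d+\varphi)$ vanishes. Its components are
$$e_k=\D f_k-f_{k-1}d-\sum_{j\ge3}f_{k-j}\varphi_j.$$
Let $f_0$ be a lift of $\varepsilon$ to the cycles of $\mathcal P$. Then $f_0d$ has values in the boundaries, and we choose $f_1$ with $\D f_1=f_0d$. Thus $e_0=e_1=0$.

Suppose that $e_j=0$ for $j<k$, with $k\ge2$. The identity $\D e+e(d+\varphi)=0$ gives $\D e_k=0$ and $e_kd=-\D e_{k+1}$. So $e_k$ induces a cocycle $\overline e_k:\mathcal C^{m-k}\to H(\mathcal P)=F^\vee$. For reasons of parity, it is zero if $k$ is even. If $k$ is odd, its class lies in
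$$\operatorname{Ext}^k_A(F^\vee,F^\vee)=H^k(\g,\operatorname{End}F)=(\Lambda^k\g^\vee)^G\cdot\mathrm{id},$$
so that $\overline e_k=\varepsilon\varphi_k+gd$, with $\varphi_k$ invariant and $g:\mathcal C^{m-k+1}\to F^\vee$. We add $\varphi_k$ to $\varphi$, and we add to $f_{k-1}$ a lift of $g$ to the cycles. This leaves the $e_j$ with $j<k$ unchanged, and kills $\overline e_k$. In both cases $e_k$ now has values in the boundaries, and we kill it by changing $f_k$.

After finitely many steps $f$ is a map of complexes. The filtration by the degree shows that the cohomology of $(\mathcal C,d+\varphi)$ is $F^\vee$, and is represented by $\mathcal C^m$. Since $f_0$ lifts $\varepsilon$, the map $f$ is a quasi-isomorphism. Its cone is an acyclic complex of projective modules over a ring of finite global dimension, hence is contractible.
\end{proof}

\section{Coherent cohomology}

\subsection{The statement}

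From now on we fix a weight $\kappa$, and put
$$\nu=\rho-w_{0,M}\kappa,$$
where $w_{0,M}$ is the longest element of $W_M$. This is the character of $Z(\m)$ on $E_\kappa^\vee$. It is regular for $M$, and the weight is called singular when $\nu$ is singular for $G$. For a $Z(\m)$-module $Y$, we write
$$Y_\nu=Y\otimes_{Z(\m)}R_\nu.$$
This functor is exact. Since $Z(\m)\to S$ is \'etale at $\nu$, the module $Y_\nu$ is the generalized eigenspace for $\nu$ whenever $Z(\m)$ acts through a quotient of finite dimension.

\begin{defi}
The Dirac cohomology $H_\D(\Pi^j,\kappa)$ is the cohomology of $\K_\nu(\Pi^j_\nu)$.
\end{defi}

\begin{theo}\label{main}
There exist a $\Z/2$-graded representation $\mathbf H$ of $G(\Af)$, and an equivariant spectral sequence
$$E_2^{a,j}=H_\D^a(\Pi^j,\kappa)\Longrightarrow\mathbf H^{a+j}.$$
The representation $\mathbf H^a$ has a finite filtration whose graded pieces are the $H^i(\kappa)$ with $i\equiv a\bmod 2$.
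\end{theo}

We define $\mathbf H$ as the hypercohomology on $\X$ of the periodic complex of sheaves $\K_\nu(\cO_\nu)$, in the limit over tame levels and cone decompositions. Since $\X$ has finite cohomological dimension, both hypercohomology spectral sequences converge. Cohomology on $\X$ commutes with filtered colimits and $R_\nu$ is flat, so $H^j(\X,\cO_\nu)=\Pi^j(K^p)_\nu$. As $\T$ is given by an idempotent, the first spectral sequence is the one in the statement. It remains to study the second one.

\subsection{The cohomology sheaves}

Let $\lambda$ be a character of $M$ such that $\nu+\lambda$ is dominant and regular for $G$. One can take a large multiple of the sum of the positive roots outside $M$. Let $\mathcal L$ be the associated line bundle on $\Fl$.

\begin{lemm}\label{twist}
There is an equivariant isomorphism $\K_\nu(\cO_\nu)\simeq\K_{\nu+\lambda}((\cO\otimes\mathcal L)_{\nu+\lambda})$.
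\end{lemm}

\begin{proof}
The twist by $\mathcal L$ translates the action of $Z(\m)$ by $\lambda$. So $(\cO\otimes\mathcal L)_{\nu+\lambda}=\cO_\nu\otimes\mathcal L$, and the operator $\theta-\nu-\lambda$ on the left is the operator $\theta-\nu$ on the right. We may work with the central cover of $G_C$ whose character lattice is $X^*(T)+\Z\rho$. Its kernel acts trivially after tensoring with $\Sp$.

For a representation $E$ of $P$, let $\Phi(E)$ be the generalized kernel of $\Omega-|\theta-\nu|^2$ on $\cO_\nu\otimes\cE$. We must identify $\Phi(V_\nu)$ and $\Phi(\lambda\otimes V_{\nu+\lambda})$, as modules over $\g$ and $R_\nu$.

Suppose that $E$ is irreducible. Then $\cO\otimes\cE$ is killed by $\n^0$, so $\Omega$ acts on it through the diagonal action of $\m^0$. A local section of $G\to\Fl$ trivializes $\m^0$ and $\cE$, and Lemma \ref{kostant} for $\m$ shows that $\prod_\eta(\Omega-|\theta+\eta|^2)=0$, where $\eta$ runs over the weights of $E$. For a general $E$, a product of such expressions vanishes. It follows that $\Phi$ is exact, and that $\Phi(E)=0$ if $-\nu$ is not a weight of $E$.

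In both $V_\nu$ and $\lambda\otimes V_{\nu+\lambda}$, the weight $-\nu$ has multiplicity one, and is a vertex of the convex hull of the weights. So each of them has exactly one irreducible subquotient for $P$ containing this weight, namely the representation $E_0$ of $M$ with extremal weight $-\nu$. Both sides are then isomorphic to $\Phi(E_0)$.
\end{proof}

Let $F$ be the representation of $G$ of highest weight $\nu+\lambda-\rho$, and let $E=\lambda\otimes F^\vee$. By Lemma \ref{twist} and Proposition \ref{regular}, the complex $\K_\nu(\cO_\nu)$ is equivariantly quasi-isomorphic to
$$\K=\big(C^\bullet(\g,\cO_\nu\otimes\cE),d+\varphi\big).$$

\begin{prop}\label{sheaves}
The odd cohomology sheaf of $\K$ is zero. Taking the component of degree $0$ identifies the even one with $\omega^\kappa$.
\end{prop}

\begin{proof}
Since $\n$ is spanned by negative roots, $F/\n F=E_\kappa^\vee\otimes\lambda$. Hence $H^0(\n,E)=E_\kappa$, and $\kappa(\mu)$ is the smallest eigenvalue of $\mu$ on $E$. The eigenvalues of $\mu$ on $H^j(\n,E)$ are therefore at least $\kappa(\mu)+j$.

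By Proposition \ref{poincare}, the element $\mu\in Z(\m)$ acts on $\mathcal H^j(\g,\cO\otimes\cE)$ with eigenvalues at most $-\kappa(\mu)-j$. Its value at $\nu$ is $-\kappa(\mu)$. So the localization at $\nu$ kills these sheaves for $j>0$, and leaves $\mathcal H^0=\omega^\kappa$ unchanged. We conclude by filtering $\K$ by the degree.
\end{proof}

\subsection{Degeneration}

The second spectral sequence now has the terms $H^i(\kappa)$ in the even rows, and zero in the odd rows. The form $\varphi$ could create differentials. We exclude them by using the action of $G(\Af)$.

\begin{lemm}\label{trivial}
For $r>0$, the trivial representation of $G(\Af)$ is not a subquotient of $H^r(0)=\varinjlim H^r(X_K^{tor},\cO_{X^{tor}_K})$.
\end{lemm}

\begin{proof}
We work over $\mathbb C$, with smooth projective compactifications. Then $H^r(0)$ is conjugate to the space of holomorphic $r$-forms on them. These forms are square integrable for the invariant metric, which has Poincar\'e growth (\cite{Mu}). The representation is thus unitary and admissible, hence semisimple.

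An invariant vector gives a holomorphic $r$-form on a component of $X$ which is invariant under $G(\Q)^+$, hence under $G(\mathbb R)^+$ by real approximation. At a point $h\in X$, the element $h(z)$ acts on the $r$-forms by $(z/\overline z)^{\pm r}$. So the form is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal A=(C^\bullet(\g,\cO),d+\varphi)$, with the same $\varphi$ as in $\K$. The element $\mu\in Z(\m)$ acts on this complex. By Proposition \ref{poincare}, it acts on $\mathcal H^j(\g,\cO)$ by $-j$. So the cohomology sheaves of $\mathcal A$ decompose under $\mu$, and the part for the eigenvalue $0$ is $\cO^{sm}$, in even degree.

Consider the spectral sequence $H^r(\X,\mathcal H^q(\mathcal A))\Rightarrow\mathbb H^{r+q}(\X,\mathcal A)$, in the limit over tame levels and cone decompositions. The section $1$ of $\cO^{sm}$ is fixed by $G(\Af)$ and killed by $\mu$. Its first non-zero differential would be an invariant vector in a subquotient of $H^r(0)$, for some $r\ge2$. By Lemma \ref{trivial}, there is none.

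Therefore, for all sufficiently fine levels and cone decompositions, $1$ lifts to a morphism $C\to\mathcal A$ in the derived category of sheaves on $\X$. The sections of $\omega^\kappa\subset\cO\otimes\cE$ are killed by $\g$, so multiplication is a map of complexes $\mathcal A\otimes_C\omega^\kappa\to\K$. By composition we get a morphism $\omega^\kappa\to\K$. It induces the identity on $\mathcal H^0$, by Proposition \ref{sheaves}.

It follows that all the differentials leaving the row $0$ in the second spectral sequence of $\K$ vanish. By periodicity the spectral sequence degenerates, and it gives the required equivariant filtration of $\mathbf H$.
\end{proof}

\subsection{The middle degree}

\begin{coro}\label{middle}
Let $\tau$ be a Hecke operator of level $K^p$, away from $p$, which is bijective on $\Pi^j(K^p)$ for all $j<d$. Then the edge map induces an isomorphism between the generalized kernels of $\tau$:
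$$(\mathbf H^{a+d})^{K^p}[\tau^\infty]\simeq H^a_\D(\Pi^d(K^p),\kappa)[\tau^\infty].$$
\end{coro}

\begin{proof}
Truncating $R\Gamma(\X,\cO)$ below the degree $d$ gives a periodic exact sequence
$$J\longrightarrow\mathbf H^{K^p}\longrightarrow H_\D(\Pi^d(K^p),\kappa)\longrightarrow J\longrightarrow\mathbf H^{K^p},$$
where $\tau$ is bijective on $J$. Each $H^i(\kappa)^{K^p}$ is a direct sum of $\tau$-stable spaces of finite dimension, namely its isotypic components under a compact open subgroup of $G(\Q_p)$. Hence $\mathbf H^{K^p}=\mathbf H_0\oplus\mathbf H_1$, where $\tau$ is bijective on $\mathbf H_1$, and $\mathbf H_0$ is $\tau$-power torsion with no non-zero $\tau$-divisible submodule. So $J$ maps into $\mathbf H_1$, and $\tau$ is bijective on the kernel and the cokernel of $J\to\mathbf H_1$. The result follows.
\end{proof}

\begin{exa}
Let $G=GL_2$, in weight one. Then $\nu$ vanishes on $\ft\cap\mathfrak{sl}_2$, so $V_\nu$ is a character and $\T$ is a twist. We have $\Pi^0_\nu=0$, since $\mathfrak{sl}_2$ acts trivially on $\Pi^0$. The spectral sequence has only the row $j=1$. Here $Z(\m)=S$, and the localization can be omitted by (\ref{homotopy}).

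A generator $z$ of the centre of $\g$ contributes the Koszul complex of $z-\nu(z)$. This operator is surjective on $\Pi^1(K^p)$, because a small central subgroup acts freely on the set of connected components of the tower. We may thus replace $\Pi^1(K^p)$ by its kernel $\Pi$. For $\mathfrak{sl}_2$, both halves of $\Sp$ are the standard representation, and the two components of $\D$ are constant multiples of $\Delta\pm\theta$. We obtain the statement made about (\ref{curve}).
\end{exa}

\section{Classicality in small slope}

\subsection{Overconvergent classes}

Suppose that $G$ is quasi-split at $p$, with $B$ and $T$ defined over $\Q_p$. Fix $K^p$, and a sufficiently large finite extension $L\subset C$ of $\Q_p$, with residue field $k_L$. Let $\mathbb T$ be the Hecke algebra over $O_L$ at the unramified primes different from $p$. Let $x:\mathbb T\to O_L$ be a system of eigenvalues, and $\mathfrak M$ the maximal ideal containing its kernel.

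\begin{hypo}\label{generic}
For some torsion-free pro-$p$ open subgroup $K_p$, the localization at $\mathfrak M$ of the cohomology with coefficients in $k_L$ of the Shimura variety of level $K^pK_p$ is concentrated in degree $d$.
\end{hypo}

Results of this kind go back to \cite{CS}. For instance, the hypothesis holds for a proper Shimura variety of abelian type, if $p$ exceeds the Coxeter numbers of $G$ and $\mathfrak M$ is generic at an odd unramified prime (\cite{YZ}, Theorem 1.5).

By taking a minimal resolution over the Iwasawa algebra, the hypothesis implies that $\widetilde H^j_{\mathfrak M}=0$ for $j\ne d$, and that $\widetilde H^d_{\mathfrak M}$ is a finite sum of copies of the space of continuous functions on $K_p$. Let $\Pi=(\widetilde H^d_{\mathfrak M}\widehat\otimes_{O_L} C)^{la}$. It is a direct summand of $\Pi^d(K^p)$, stable under $Z(\m)$ by continuity. The Poincar\'e lemma for locally analytic functions on $K_p$ gives, for every $\fb$-module $E$ of finite dimension,
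\begin{equation}\label{acyclic}
H^i(\fb,\Pi\otimes E)=0\qquad(i>0).
\end{equation}

Let $T_0$ be the maximal compact subgroup of $T(\Q_p)$, and $U_0\subset U(\Q_p)$ a compact open subgroup normalized by $T_0$. Let $T^+$ be the monoid of the $t\in T(\Q_p)$ with $tU_0t^{-1}\subset U_0$, and put $n(t)=[U_0:tU_0t^{-1}]$. If $Y$ is a smooth representation of $B(\Q_p)$, then $T^+$ acts on $Y^{U_0}$ by the operators
$$n(t)^{-1}\sum_{u\in U_0/tU_0t^{-1}}ut.$$
Fix a smooth character $\chi:T(\Q_p)\to L^\times$. If $\mathbb T$ acts on $Y$, we write $Y[x,\chi]$ for the generalized eigenspace of $\mathbb T$ and $T^+$ in $Y^{U_0}$. For an admissible representation of $G(\Q_p)$, it is a generalized eigenspace in the Jacquet module.

For $\sigma\in W\nu$, consider the smooth representation $Y(\sigma)=(\Pi\otimes(\rho-\sigma))^{\fb}$ of $B(\Q_p)$. It consists of the highest weight vectors of weight $\sigma-\rho$, and $Z(\g)$ acts on it through $\sigma$. Let $\sigma_0$ be the dominant element of $W\nu$.

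\begin{defi}
The space of overconvergent classes attached to $(x,\chi)$ is $H=Y(\sigma_0)[x,\chi]$. Put $a(t)=n(t)\chi(t)(\sigma_0-\rho)(t)$. We say that $\chi$ has small slope if for every $\sigma\in W\nu$ different from $\sigma_0$, there exists $t\in T^+$ with
$$v(a(t))<v\big((\sigma_0-\sigma)(t)\big).$$
\end{defi}

There is no condition for the elements of $W$ which fix $\sigma_0$. In particular an ordinary character, that is one with $v(a(t))=0$ for all $t$, has small slope in every weight. For $GL_2$ in weight $k\ge2$ we find Coleman's bound $k-1$.

We recall the finiteness properties of these spaces. Fix $t_0\in T^+$ which strictly contracts $U$, and write $Y^\flat$ for the subspace of $Y^{U_0}$ where $T_0$ acts by $\chi$. The functor $Y\mapsto Y^\flat$ is exact on smooth representations. Let us say that $Y$ is of Fredholm type if $Y^\flat$ is the direct sum of a finite-dimensional space where $t_0-\chi(t_0)$ is nilpotent, and of a space where it is bijective. This class is stable under kernels, cokernels and extensions, and $Y\mapsto Y[x,\chi]$ is exact on it.

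The $Y(\sigma)$ are of Fredholm type, because $t_0$ acts compactly and improves the radius of analyticity (\cite{Em2}, section 4.2). The Riesz decomposition commutes with the extension of scalars, so $H=H_L\otimes_LC$, where $H_L$ is a Galois representation of finite dimension contained in $\widetilde H^d_{\mathfrak M}[1/p]$. By Theorem \ref{input}(4), the Sen operator of $H$ is $\pm\mu$.

\subsection{The classicality theorem}

Let
$$c=\sum_i\dim H^i(\kappa)^{K^p}[x,\chi]$$
be the number of classical classes of weight $\kappa$ with the given generalized eigenvalues.

\begin{theo}\label{classical}
Assume Hypothesis \ref{generic}, and that $\chi$ has small slope.
\begin{enumerate}
\item The operator $\xi(\theta-\nu)$ on $H_\nu\otimes\Sp_\rho$ has square zero, and its cohomology has dimension $2^lc$.
\item We have $c\le\dim H_\nu$, with equality if and only if the Sen operator is semisimple on $H_\nu$.
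\item If the stabilizer of $\nu$ in $W$ has order $2$, then $c=\dim H_\nu-2r$, where $r$ is the rank of the nilpotent part of the Sen operator on $H_\nu$.
\end{enumerate}
In particular, if $H_L$ is Hodge--Tate and $H_\nu\ne0$, then $(x,\chi)$ occurs in the classical coherent cohomology of weight $\kappa$.
\end{theo}

If $\nu$ is regular, then $\theta=\nu$ on $H_\nu$, because $Z(\g)\to S$ is \'etale at $\nu$. We then recover the usual statement that the classes of small slope are classical.

\subsection{Proof of the theorem}

Let $\K=\K_\nu(\Pi_\nu)$, with $\g$ acting by the operators $L_x$. Let $Q$ be its cohomology. We compute in two ways the cohomology of the total complex $C^\bullet(\fb,\K)$. The first way uses a variant of Kalkman's automorphism (see \cite{Me}, chapter 6).

\begin{lemm}\label{first}
There is an isomorphism $H(C^\bullet(\fb,\K))\simeq\Lambda^\bullet\ft^\vee\otimes Q$, equivariant for $B(\Q_p)$ and $\mathbb T$.
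\end{lemm}

\begin{proof}
Let $(e_a)$ be a basis of $\fb$, and $e^a$ the exterior multiplications by the dual basis. They anticommute with the odd operators on $\K$. The total differential is $\D+d_1+d_0$, where $d_1=\sum e^aL_{e_a}$, and $d_0$ is the differential for trivial coefficients. Put
$$\iota=\tfrac12\sum_ae^a\gamma(e_a),\qquad d_2=\tfrac12\sum_{a,b}e^ae^b\gamma([e_a,e_b]).$$
The operator $\iota$ is even, nilpotent and $B$-invariant. From (\ref{homotopy}) we get
$$[\D,\iota]=-d_1,\qquad[d_1,\iota]=d_2,\qquad[d_0,\iota]=-\tfrac12d_2.$$
Moreover $[d_2,\iota]$ is a multiple of $\sum([e_a,e_b],e_c)e^ae^be^c$, which vanishes because $\fu$ is orthogonal to $\fb$. Therefore
$$\exp(-\iota)(\D+d_1+d_0)\exp(\iota)=\D+d_0.$$
The cohomology of the right-hand side is $H^\bullet(\fb)\otimes Q$, and $H^\bullet(\fb)=\Lambda^\bullet\ft^\vee$.
\end{proof}

\begin{lemm}\label{second}
The complex $C^\bullet(\fb,\K)$ is quasi-isomorphic to $(J\otimes\Sp_\rho,\xi(\theta-\nu))$, where $J=(\Pi_\nu\otimes V_\nu\otimes\rho)^\fb$ and $B(\Q_p)$ acts only on $J$. The representation $J$ has a filtration whose graded pieces are the $Y(\sigma)_\nu$ for $\sigma\in W\nu$, each occurring once.
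\end{lemm}

\begin{proof}
Property (\ref{acyclic}) passes to $\Pi_\nu$ by flatness, and to the direct summand $\K$ of $\Pi_\nu\otimes V_\nu\otimes\Sp$. So our complex is quasi-isomorphic to $\K^\fb$.

Filter $\Sp$ by $\fb$-submodules, starting with $\Sp_\rho$. If $\eta$ is a weight of $\Sp$, then $\Omega$ acts on $(\T\Pi_\nu\otimes\eta)^\fb$ both by $|\rho-\eta|^2$ and by $|\theta-\nu|^2$. For $\eta\ne\rho$ the difference is a unit of $R_\nu$, and the space is zero. Hence $\K^\fb=(\T\Pi_\nu\otimes\Sp_\rho)^\fb$. On this space $D=0$, by Lemma \ref{top}. A highest weight vector of weight $-\rho$ in $\Pi_\nu\otimes V_\nu$ is killed by $\Omega$, so it lies in $\T\Pi_\nu$. This proves the first assertion.

Now filter $V_\nu$ by $\fb$-submodules. By (\ref{acyclic}), the graded pieces of $J$ are the $(\Pi_\nu\otimes(\rho-\sigma))^\fb$, where $-\sigma$ runs over the weights of $V_\nu$, with multiplicity. The algebra $Z(\g)$ acts on such a piece through $\sigma$, so the piece vanishes unless $\sigma\in W\nu$. These weights are extremal, and have multiplicity one.
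\end{proof}

\begin{proof}[Proof of (1)]
Let $\sigma\in W\nu$ be different from $\sigma_0$. If $Y(\sigma)[x,\chi]$ is not zero, it contains an eigenvector. This is a vector of $\Pi$ on which $\sum_u ut$ has the eigenvalue $a(t)\cdot(\sigma-\sigma_0)(t)$, for all $t\in T^+$. These operators preserve the unit ball of completed cohomology, which contradicts the small slope condition. So $J[x,\chi]=H_\nu$.

By Lemmas \ref{first} and \ref{second}, the representation $Q$ of $B(\Q_p)$ is smooth and of Fredholm type, and
$$H\big(H_\nu\otimes\Sp_\rho,\xi(\theta-\nu)\big)\simeq\Lambda^\bullet\ft^\vee\otimes Q[x,\chi].$$
Completed cohomology is the sum of its localizations at finitely many maximal ideals of $\mathbb T$. Choose $\tau\in\ker x$ which lies in none of them except $\mathfrak M$. Then $\tau$ is bijective on $\Pi^j(K^p)$ for $j<d$, and on the complement of $\Pi$ in $\Pi^d(K^p)$. By Corollary \ref{middle}, $Q[\tau^\infty]$ has a filtration with graded pieces $H^i(\kappa)^{K^p}[\tau^\infty]$. These are admissible, so $\mathbb T$ and $T^+$ act locally finitely on their $U_0$-invariants. Hence $\dim Q[x,\chi]=c$.
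\end{proof}

Since $\dim\Sp_\rho=2^l$, we get $c\le\dim H_\nu$, with equality if and only if $\theta=\nu$ on $H_\nu$. The nilpotent part of the Sen operator on $H_\nu$ is $\pm(\theta-\nu)(\mu)$. Part (2) is therefore a consequence of the next lemma.

\begin{lemm}
If $(\theta-\nu)(\mu)$ vanishes on $H_\nu$, then so does $(\theta-\nu)(h)$ for every $h\in\ft$.
\end{lemm}

\begin{proof}
We deform the weight. Let $W'$ be the set of the $w\in W$ with $w\sigma_0=\nu$. The stabilizer of $\mu$ is $W_M$, and $\nu$ is regular for $M$, so the $w^{-1}\mu$ for $w\in W'$ are distinct. We can thus choose $\zeta\in\ft^\vee$ such that the numbers $(w\zeta)(\mu)$, for $w\in W'$, are distinct.

Extend the logarithm to a homomorphism $T(\Q_p)\to\ft$. Let $\psi_k$ be the module $C[s]/s^k$, on which $B(\Q_p)$ acts by $\exp(-s\,\zeta\circ\log)$, and put $Y_k=(\Pi\otimes(\rho-\sigma_0)\otimes\psi_k)^\fb$. By (\ref{acyclic}), there are exact sequences $0\to Y_j\to Y_{j+k}\to Y_k\to0$. So the $Y_k$ are of Fredholm type, and
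$$\widehat H=\varprojlim_kY_k[x,\chi]_\nu$$
is a free $C[[s]]$-module with $\widehat H/s=H_\nu$. The algebra $Z(\g)$ acts on it through $\sigma_0+s\zeta$. Thus $\widehat H$ is a module over the local factor at $\nu$ of $S\otimes_{Z(\g)}C[[s]]$. The point $\sigma_0+s\zeta$ is regular, so after inverting $s$ this factor is a product of copies of $C((s))$. They are indexed by $W'$, and $\theta=\nu+s\,w\zeta$ on the copy of index $w$.

By assumption $(\theta-\nu)(\mu)=sb$ for some endomorphism $b$ of $\widehat H$. Given $h$, choose a polynomial $q$ over $C$ with $q((w\zeta)(\mu))=(w\zeta)(h)$ for all $w\in W'$. Then $(\theta-\nu)(h)=s\,q(b)$ on $\widehat H[1/s]$, hence on $\widehat H$. It remains to reduce modulo $s$.
\end{proof}

\begin{proof}[Proof of (3)]
Let $\beta$ be the positive root whose reflection fixes $\nu$. It is not a root of $M$, so $\beta(\mu)=1$. The ring $R_\nu$ acts on $H_\nu$ through its fibre over the character $\nu$ of $Z(\g)$. This fibre is $C[\epsilon]/\epsilon^2$, with $\theta-\nu=\epsilon\beta$. So $\pm\epsilon$ is the nilpotent part of the Sen operator, and the differential in (1) is $\epsilon\otimes\xi(\beta)$. As $\xi(\beta)$ is invertible, the differential has rank $2^lr$, and its cohomology has dimension $2^l(\dim H_\nu-2r)$.
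\end{proof}

\end{document}
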